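\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[all]{xy}
\usepackage{hyperref}
\subjclass[2020]{14F42, 55S10, 55P91, 20G05}
\keywords{Equivariant motivic homotopy, Bredon motivic cohomology, Steenrod algebra, tilting modules}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\M}{\mathbf{M}}
\newcommand{\Hm}{\mathbf{H}}
\newcommand{\EG}{\mathbf{E}G}
\newcommand{\BG}{\mathbf{B}G}
\newcommand{\EGt}{\widetilde{\mathbf{E}}G}
\newcommand{\Es}{\mathrm{E}_{\bullet}G}
\newcommand{\Bs}{\mathrm{B}_{\bullet}G}
\newcommand{\SH}{\mathrm{SH}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\pis}{\pi_{*,*}}
\newcommand{\wA}{\widehat{A}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cC}{\mathcal{C}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\coker}{coker}
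\DeclareMathOperator{\spec}{Spec}
\DeclareMathOperator{\proj}{Proj}
\DeclareMathOperator*{\colim}{colim}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{remark}[equation]{Remark}

\begin{document}
\title{The Steenrod algebra for Bredon motivic cohomology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We compute the dual Steenrod algebra of mod $2$ Bredon motivic cohomology for the group of order two, over every perfect field of characteristic not two. It splits into suspended smash powers of one two-cell complex, and its indecomposable summands correspond to the tilting modules of $\SL_2$ in characteristic two. This expresses all groups of bistable operations, and all Bredon motivic cohomology groups of the field, in terms of Milnor $K$-theory.
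\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

Much of what can be computed in motivic homotopy theory rests on Voevodsky's determination of the motivic Steenrod algebra \cite{V:rpo}, \cite{V:EM}, which was extended to positive characteristic in \cite{HKO}. If $\Hm$ is the mod $2$ motivic cohomology spectrum, one form of the result is a splitting
\begin{equation}\label{eq:voev}
\Hm\wedge\Hm\simeq\bigvee_I S^{a_I,b_I}\wedge\Hm,
\end{equation}
indexed by the monomials in Milnor's generators $\tau_i$ and $\xi_i$. It lists all bistable operations, and it is the starting point for the motivic Adams spectral sequence.

For varieties with an involution, the role of $\Hm$ is played by the Bredon motivic cohomology of Heller, Voineagu and {\O}stv{\ae}r \cite{HVO:canc}. In \cite{HVO} they represent its mod $2$ version by a commutative ring spectrum $\M=\M\underline{\Z/2}$ in $\SH_{C_2}(k)$ and prove a Beilinson--Lichtenbaum theorem. They present this as a step towards two further goals: the Bredon motivic cohomology of a field, and the $C_2$-equivariant motivic Steenrod algebra. The cohomology of a field has since been computed for algebraically closed fields of characteristic zero \cite{HVO:C}, for the real numbers \cite{DV}, and in small weights for other fields \cite{Voi}. We know of no earlier computation of the Steenrod algebra over any field.

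We compute both over all perfect fields of characteristic not two. The answer involves one complex which is not a sphere. Let $\sigma$ be the sign representation, and let $T$ and $T^\sigma$ be the Thom spaces of the trivial and the sign line. Squaring the coordinate is an equivariant map $\theta\colon T^\sigma\to T$. Put
\[
K=\mathrm{cofib}(\theta\colon T^\sigma\to T),\qquad \TT=T\wedge T^{\sigma}.
\]
Our main result, proved in Section \ref{s:split}, is the following analog of \eqref{eq:voev}.

\begin{theorem}\label{thm:A}
There is an equivalence of $\M$-modules $\M\wedge\M\simeq\mathbf{X}\wedge\M$, where
\[
\mathbf{X}=(S^0\vee S^1)\wedge\bigwedge_{i\geq0}
\Bigl[\bigl(S^0\vee(\TT^{2^i-1}\wedge K)\vee\Sigma\TT^{2^{i+1}-1}\bigr)\wedge\bigvee_{j\geq0}\TT^{j(2^{i+1}-1)}\Bigr].
\]
\end{theorem}

The infinite product is to be expanded, keeping the terms in which almost all factors are $S^0$. Thus $\mathbf{X}$ is a wedge of finite complexes $X_\alpha$ of the form $\Sigma^c\TT^m\wedge K^{\wedge n}$.

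The modules $K^{\wedge n}\wedge\M$ split further, in a way governed by modular representation theory. Let $L$ be the standard representation of the algebraic group $\SL_2$ over $\F_2$, and let $Q_m$ be the indecomposable tilting module of highest weight $m$. Let $d(n,j)$ be the multiplicity of $Q_{n-2j}$ as a summand of $L^{\otimes n}$. These numbers are determined by Donkin's character formula \cite{Don}.

\begin{theorem}\label{thm:B}
There are $\M$-modules $K_m$, $m\geq 0$, with local endomorphism rings, such that
\[
K^{\wedge n}\wedge\M\simeq\bigvee_{0\leq j\leq n/2}\bigl((\Sigma\TT)^{j}\wedge K_{n-2j}\bigr)^{\vee d(n,j)} .
\]
The underlying $\Hm$-module of $K_m$ is free of rank $\dim Q_m\geq m+1$, and a suspension of every $K_m$ occurs in $\M\wedge\M$. The module $\M\wedge\M$ is not a wedge of suspensions of $\M$ by spheres, and the dual Steenrod algebra is not flat over $H^{\star,\star}_{C_2}(k,\underline{\Z/2})$.
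\end{theorem}

So the dual Steenrod algebra has indecomposable summands of arbitrarily large rank. This holds even over $\mathbb{C}$, where its Betti realization is free.

To describe the homotopy groups, let $k_*=K^M_*(k)/2$, with $k_n$ in degree $(-n,-n)$, and let $\rho\in k_1$ be the class of $-1$. Take variables $r$ and $v$ of degrees $(1,0)$ and $(-2,-1)$, and define subrings of $k_*[r^{\pm1},v^{\pm1}]$ by
\[
C=k_*[r,\;v^{-1},\;r^2v],\qquad J=k_*[r^{-1},\;r^2v+\rho r].
\]
Give $L$ a basis $e_1,e_2$ of degrees $(2,1)$ and $(3,1)$. Let $\gamma$ act by $\gamma e_1=e_1$ and $\gamma e_2=(rv+\rho)e_1+ve_2$, and diagonally on tensor powers.

\begin{theorem}\label{thm:C}
Let $n\geq0$ and $p,q\in\Z$. Put $Q=L^{\otimes n}$ and consider the natural map
\[
\delta\colon k_*[r,v]\otimes Q\longrightarrow
\frac{k_*[r,v^{\pm1}]\otimes Q}{v^q\gamma(C\otimes Q)}\oplus
\frac{k_*[r^{\pm1},v]\otimes Q}{r^pJ\otimes Q}.
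\]
There are exact sequences of $\F_2$-vector spaces
\[
0\to(\coker\delta)_{a+1,b}\to\pi_{a+2q,b+q}(S^{p\sigma}\wedge T^{q\sigma}\wedge K^{\wedge n}\wedge\M)\to(\ker\delta)_{a,b}\to0 .
\]
\end{theorem}

The case $n=0$ gives the Bredon motivic cohomology of $k$ in all four gradings. Combined with Theorem \ref{thm:A}, the general case gives every group of the dual Steenrod algebra and every group of bistable operations (Corollary \ref{cor:groups}).

We also determine the products in the cohomology of $k$. In the degrees of the spheres $S^{a,b}\wedge T^{q\sigma}$ we determine the products in the dual Steenrod algebra and the composition of operations. These descriptions hold modulo explicit ideals of square zero, and we do not resolve the resulting extension problems. After passing to sheaves on a conic the ideal in the dual Steenrod algebra disappears and flatness is restored, so that the Hopf algebroid structure is completely determined there (Corollary \ref{cor:sheaf}).

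Two topological computations are the models for this work. Hu and Kriz \cite{HK}, building on Greenlees' Borel computation \cite{Gre}, showed that the $C_2$-equivariant dual Steenrod algebra is free. From them we take the method of expanding the right unit as a power series in the Tate square. Sankar and Wilson \cite{SW} split the $C_p$-equivariant dual Steenrod algebra using the cofiber of the degree $p$ map $S^\lambda\to S^2$; see also \cite{HKSZ}. Theorem \ref{thm:A} has the same shape as their splitting, although their summands decompose into complexes with at most two cells. They construct generators by norms and homology suspensions. We instead write down generators on the Borel part and on geometric fixed points, and glue. This has to be done with the geometric space $\mathbf{E}C_2$, because the underlying spectrum and the geometric fixed points do not detect motivic equivalences.

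The paper is organized as follows. Section \ref{s:back} states the results we quote. In Section \ref{s:lat} we compute the geometric fixed points of $\M$ and describe modules by pairs of lattices, and Section \ref{s:K} finds the lattices of $K$. Theorems \ref{thm:A}, \ref{thm:B} and \ref{thm:C} are proved in Sections \ref{s:split}, \ref{s:tilt} and \ref{s:groups}. Section \ref{s:ops} treats products and operations.

\subsection*{Notation and Conventions:}
The field $k$ is perfect of characteristic not $2$, and $G=C_2$. We use the stable $\infty$-category $\SH_G(k)$ of \cite{Hoy}, whose homotopy category is that of \cite{HVO}; see \cite[\S2]{GH}. Objects of $\SH(k)$ are given the trivial action. We write $X^e$ for the underlying spectrum and $X^G$ for the fixed points of $X$.

We put $\pi_{a,b}X=[S^{a,b},X]$ and call $b$ the \emph{weight}. All degrees are homological, so a class in $H^{a,b}$ has degree $(-a,-b)$. In the indexing of \cite{HVO},
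\[
H^{a+p\sigma,b+q\sigma}_{C_2}(k,\underline{\Z/2})=\pi_{-a,-b}(S^{(p-2q)\sigma}\wedge T^{q\sigma}\wedge\M).
\]
Since $\pi_{0,0}\M=\F_2$, the homotopy rings of commutative $\M$-algebras are strictly commutative. For a smash square, the left unit is left unmarked and the right unit is marked with a prime.

\section{Background}\label{s:back}

\subsection{The motivic Steenrod algebra}
By the Milnor conjecture \cite{V:Z2}, we have $\HH:=\pis\Hm=k_*[\tau]$, with $\tau$ of degree $(0,-1)$. For $Y$ smooth, $H^{a,b}(Y)$ vanishes if $b<0$, if $b=0\neq a$, or if $a>b+\dim Y$.

Let $U_n=\A(n\sigma)\setminus\{0\}$, $\EG=\colim U_n$ and $\BG=\EG/G$. By \cite[Theorem 6.10]{V:rpo},
\[
B:=H^{*,*}(\BG)=\HH[u,v]/(u^2+\tau v+\rho u),
\]
and $H^{*,*}(Y\times\BG)=H^{*,*}(Y)\otimes_\HH B$. Here $u\in H^{1,1}$ is the class of the double cover, and $v\in H^{2,1}$ is the Chern class of the associated line bundle. The only nonzero homogeneous element of $B$ of weight $\geq0$ is $1$.

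By \cite[\S12]{V:rpo}, \cite[Theorem 3.49]{V:EM} and \cite[Theorem 1.1, \S5]{HKO},
\[
A:=\pis(\Hm\wedge\Hm)=\HH[\tau_0,\tau_1,\dots,\xi_1,\xi_2,\dots]/(\tau_i^2+\tau'\xi_{i+1}+\rho\tau_{i+1}),
\]
where $\tau'=\tau+\rho\tau_0$, $|\xi_i|=(2^{i+1}-2,2^i-1)$ and $|\tau_i|=|\xi_i|+(1,0)$. We put $\xi_0=1$. As a left module $\Hm\wedge\Hm$ is free on the monomials which are square-free in the $\tau_i$. As a right module it is free on their conjugates. The ideal of $A$ generated by the elements of negative weight is therefore generated by $\HH_{<0}$ through either unit. The quotient is
\[
\overline{A}=\F_2[\xi_1,\xi_2,\dots]\otimes\Lambda[\tau_0,\tau_1,\dots].
\]
In the graded power series ring $\wA:=\pis F(\BG_+,\Hm\wedge\Hm)=A[[v]]\{1,u\}$ we have
\begin{equation}\label{eq:coaction}
u'=u+\sum_{i\geq0}\tau_iv^{2^i},\qquad v'=\sum_{i\geq0}\xi_iv^{2^i}.
\end{equation}
In particular $v=\lambda v'$ for a unit $\lambda\in\wA$ with $\lambda\equiv1$ modulo $v$.

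\subsection{Motivic isotropy separation}
The cofiber $\EGt$ of $\EG_+\to S^0$ is $\colim T^{n\sigma}$, formed along the zero section $V\colon S^0\to T^\sigma$. The map $a_\sigma\colon S^0\to S^\sigma$ is also invertible on $\EGt$ \cite[Proposition 2.9]{HVO}. Put
\[
X^h=F(\EG_+,X),\qquad X^\Phi=\EGt\wedge X,\qquad X^t=\EGt\wedge X^h .
\]
We use the following facts from \cite[\S\S2--4]{GH}; for the last assertion of (2), see also \cite[\S1.2]{Bac}.
\begin{enumerate}
\item The Tate square is cartesian: $X\simeq X^h\times_{X^t}X^\Phi$.
\item The functor $\Phi X=(X^\Phi)^G$ is symmetric monoidal, preserves colimits, and is the identity on $\SH(k)$. If $\Phi X=0$, then $X^\Phi=0$.
\item If $U$ is smooth and quasi-projective with free action, then pullback gives an equivalence $\SH(U/G)\simeq\SH_G(U)$, and $U\times\EG\to U$ is an equivalence.
\end{enumerate}
Call $f$ a \emph{Borel equivalence} if its restriction to every $U_n$ is an equivalence, or equivalently if $\EG_+\wedge f$ is one. The map $X\to X^h$ is a Borel equivalence, and $(-)^h$ inverts Borel equivalences. A map $f$ is an equivalence if and only if it is a Borel equivalence and $f^\Phi$ is an equivalence.

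\subsection{Bredon motivic cohomology}
We need three properties of $\M$.
\begin{enumerate}
\item[(a)] If $Y$ is smooth with trivial action, forgetting the action gives an isomorphism $\M^{*,*}(Y)\cong H^{*,*}(Y)$ \cite[Proposition 3.15]{HVO}.
\item[(b)] If $U$ is smooth and quasi-projective with free action, pullback gives an isomorphism $H^{*,*}(U/G)\cong\M^{*,*}(U)$ \cite[Proposition 3.16]{HVO}.
\item[(c)] There is a class $W\in\pi_{2,1}(T^\sigma\wedge\M)$ which becomes invertible in $\M^h$ \cite[Lemma 5.2, Theorem 5.4]{HVO}.
\end{enumerate}
By (a), the ring map $\M^G\to\M^e=\Hm$ is an equivalence. The counit is therefore a ring map $\iota\colon\Hm\to\M$.

\begin{lemma}\label{lem:borel}
The map $\iota$ is a Borel equivalence. Hence $\pis\M^h=B$ and $\pis(\M\wedge\M)^h=\wA$, with right unit given by \eqref{eq:coaction}. In $\M^h$ we have $V=vW$.
\end{lemma}
\begin{proof}
By (3) and (b), $\iota$ induces an isomorphism on the bigraded cohomology of each smooth affine $G$-scheme over $U_n$. The Tate twists of these schemes generate $\SH_G(U_n)$ by (3). This proves the first claim, and the second follows from (3).

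The element $V/W$ lies in $B_{-2,-1}=\F_2v$. By the cofiber sequence $U_{1+}\to S^0\to T^\sigma$, it generates the kernel of $B\to H^{*,*}(U_1/G)$. Since $U_1/G=\mathbb{G}_m$, this kernel contains $v$. So $V/W=v$.
\end{proof}

It follows that $\pis X^t=(\pis X^h)[v^{-1}]$ for every $\M$-module $X$.

\section{Geometric fixed points and lattices}\label{s:lat}

Put $x=u/v$ and $y=1/v$ in $B[v^{-1}]$. Their degrees are $(1,0)$ and $(2,1)$, and $x^2=\tau y+\rho xy$. The next result is a companion to the calculation of the cohomology of $\EGt$ in \cite{HVO:C}.

\begin{proposition}\label{prop:phi}
The map $\pis\M^\Phi\to B[v^{-1}]$ is injective, with image
\[
C=\HH\{x^\epsilon y^j : \epsilon\in\{0,1\},\ j\geq0\}.
\]
The $\Hm$-module $\Phi\M$ is free on these monomials, and $B\cap C=\HH$.
\end{proposition}

We will see in Section \ref{s:groups} that this is the ring $C$ of the introduction.

\begin{proof}
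Let $Y$ be smooth with trivial action. Write $B_Y=H^{*,*}(Y)\otimes_\HH B$, and write $C_Y$ for the $\M^\Phi$-cohomology of $Y$. The $\M^t$-cohomology of $Y$ is $B_Y[v^{-1}]$. Since $H^{*,*}(Y)\to B_Y$ is injective, the Tate square gives a short exact sequence
\[
0\to H^{*,*}(Y)\to B_Y\oplus C_Y\to B_Y[v^{-1}]\to0 .
\]
Thus $C_Y$ is a submodule of $B_Y[v^{-1}]$, with $C_Y\cap B_Y=H^{*,*}(Y)$ and $C_Y+B_Y=B_Y[v^{-1}]$.

Take $Y=\spec(k)$ and write $x^\epsilon y^j$ as a sum of an element of $B$ and an element of $C_Y$ of the same degree. The weight is $j\geq0$, so the first summand is $0$ or $1$. Hence $x^\epsilon y^j\in C_Y$.

For general $Y$, the module $B_Y[v^{-1}]$ has an $H^{*,*}(Y)$-basis consisting of the $x^\epsilon y^j$ and the monomials $u^\epsilon v^j\neq1$ of $B$. The submodule $C_Y$ contains the span of the first set and meets the span of the second trivially. So it is free on the first set. As this holds for all $Y$, the module $\Phi\M$ is free.
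\end{proof}

\begin{definition}
Let $X$ be an $\M$-module.
\begin{enumerate}
\item A \emph{Borel basis} of $X$ is a family $e_j\in\pi_{a_j,b_j}X^h$ such that $\bigvee S^{a_j,b_j}\wedge\M\to X^h$ is a Borel equivalence, and such that for each $c$ only finitely many $j$ have $a_j-b_j\leq c$.
\item A \emph{$\Phi$-basis} of $X$ is a family $\varepsilon_j\in\pi_{a_j,b_j}X^\Phi$ such that $\bigvee S^{a_j,b_j}\wedge\M^\Phi\to X^\Phi$ is an equivalence.
\end{enumerate}
\end{definition}

For example, $T^{q\sigma}\wedge\M$ has Borel basis $W^q$ and $\Phi$-basis $V^q=v^qW^q$. Products of bases of $X$ and $X'$ are bases of $X\wedge_\M X'$.

\begin{lemma}\label{lem:bases}
Let $X$ be an $\M$-module.
\begin{enumerate}
\item Suppose that $X$ has a Borel basis $(e_j)$. Then $\pis X^h=\prod_jBe_j$. Any homogeneous family in $\pis X^h$ which reduces to a basis of $\pis X^e\otimes_\HH\F_2$ is a Borel basis.
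\item Suppose that $X$ has a $\Phi$-basis on whose degrees $2a-3b$ is bounded below. Any homogeneous family in $\pis X^\Phi$ which reduces to a basis of $\pis X^\Phi\otimes_C\F_2$ is a $\Phi$-basis.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) The group $H^{a,b}(U_n/G)$ vanishes for $a-b>n$. So in each degree only finitely many $e_j$ contribute to the $X$-cohomology of $U_n$. Passing to the limit gives the product formula.

Let $(f_j)$ be a family as in the statement. After a linear change of the $e_j$ in each degree, we may assume that the two families have the same index set and the same reductions. Over $U_n$, the $f_j$ define an endomorphism $1+\nu$ of $\bigvee S^{a_j,b_j}\wedge\M$. The entry of $\nu$ from $j$ to $l$ lies in $H^{a_l-a_j,b_l-b_j}(U_n/G)$. It vanishes unless $b_l>b_j$, because $H^{0,0}(U_n/G)=\F_2$ is detected on an orbit. The entry of any power of $\nu$ from $j$ to $l$ vanishes unless $a_l-b_l\leq a_j-b_j+n$, and this leaves finitely many $l$. Hence each summand is killed by a power of $\nu$, and $1+\nu$ is an equivalence.

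(2) The function $2a-3b$ is positive on the degrees of $\tau$, $k_1$, $x$ and $y$. So $C$ is connected for this grading, and $\pis X^\Phi$ is free and bounded below. By the graded Nakayama lemma the family is a $C$-basis. It then differs from the given $\Phi$-basis by an invertible matrix.
\end{proof}

\begin{lemma}\label{lem:glue}
Let $X$, $X'$ and $X''$ be $\M$-modules.
\begin{enumerate}
\item Suppose that $X$ has a finite Borel basis and a finite $\Phi$-basis. A $B$-linear map $\pis X^h\to\pis X'^h$ and a $C$-linear map $\pis X^\Phi\to\pis X'^\Phi$ come from a single module map $X\to X'$ if and only if they induce the same map $\pis X^\Phi\to\pis X'^t$.
\item If $f\colon X\to X'$ has $f^\Phi=0$ and $g\colon X'\to X''$ has $g^h=0$, then $gf=0$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Module maps $X\to X'^h$ correspond to choices of images for the Borel basis. Module maps from $X$ to $X'^\Phi$ or to $X'^t$ correspond to choices of images for the $\Phi$-basis. Now map $X$ into the Tate square of $X'$.

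(2) The map $f$ lifts to $\EG_+\wedge X'$, and $g$ vanishes on $\EG_+\wedge X'$.
\end{proof}

\section{The cofiber of the squaring map}\label{s:K}

Write $T^\sigma=\A(\sigma)/U_1$ and $T=\A^1/\mathbb{G}_m$, and let $\theta$ be induced by $t\mapsto t^2$.

\begin{lemma}\label{lem:theta}
The map $\theta\wedge\M$ is nonzero, but $(\theta\wedge\M)^h$ and $(\theta\wedge\M)^\Phi$ are zero.
\end{lemma}
\begin{proof}
The generator of $\widetilde{\M}^{2,1}(T)$ is the boundary of the class $[t]\in H^{1,1}(\mathbb{G}_m)$. Squaring identifies $U_1/G$ with $\mathbb{G}_m$. By (b), the pullback of $[t]$ to $U_1$ is therefore not in the image of $\M^{1,1}(\A(\sigma))=k_1$. Its boundary, which is the class of $\theta$, is thus nonzero.

The two components of any element of $\pis(T^{-\sigma}\wedge\M)$ lie in $BW^{-1}$ and in $CV^{-1}=yCW^{-1}$, and they agree in $B[v^{-1}]W^{-1}$. They vanish because $B\cap yC=0$.
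\end{proof}

\begin{proposition}\label{prop:K}
The module $K\wedge\M$ has a Borel basis $e_1,e_2$ of degrees $(2,1)$, $(3,1)$ and a $\Phi$-basis $\varepsilon_1,\varepsilon_2$ of degrees $(2,1)$, $(1,0)$, such that in $\pis(K\wedge\M)^t$
\[
\varepsilon_1=e_1,\qquad\varepsilon_2=ue_1+ve_2 .
\]
\end{proposition}
\begin{proof}
By Lemma \ref{lem:theta}, the cofiber sequence $T\wedge\M\to K\wedge\M\to\Sigma T^\sigma\wedge\M$ splits after applying $(-)^h$ or $(-)^\Phi$. Let $e_1$ and $\varepsilon_1$ be the bottom cell, and let $e_2$ and $\varepsilon_2$ lift $\Sigma W$ and $\Sigma V$. Since $V=vW$, we have $\varepsilon_2=ce_1+ve_2$ for some
\[
c\in B[v^{-1}]_{-1,-1}=k_1\oplus\F_2u .
\]
After adding a $k_1$-multiple of $\varepsilon_1$ to $\varepsilon_2$, we have $c=0$ or $c=u$.

If $c=0$, then Lemma \ref{lem:glue} gives a map $\Sigma T^\sigma\wedge\M\to K\wedge\M$ with $\Sigma W\mapsto e_2$ and $\Sigma V\mapsto\varepsilon_2$. Its composite with the projection preserves both bases, so is an equivalence. The cofiber sequence then splits, which contradicts Lemma \ref{lem:theta}. Hence $c=u$.
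\end{proof}

\section{Splitting the dual Steenrod algebra}\label{s:split}

From now on $\M\wedge\M$ is an $\M$-algebra through the right factor, so that $u,v,x,y$ act as $u',v',x',y'$. The twist carries all statements to the left module structure. Put $P=\pis(\M\wedge\M)^\Phi$.

\begin{lemma}\label{lem:P}
The module $\M\wedge\M$ satisfies both hypotheses of Lemma \ref{lem:bases}, and $P=C\otimes_\HH A\otimes_\HH C$. The two reductions in that lemma are $\overline{A}$ and
\[
\overline{P}=P\otimes_C\F_2=\F_2[y]\otimes\Lambda[x]\otimes\overline{A}.
\]
The map $P\to\pis(\M\wedge\M)^t=\wA[v^{-1}]$ is the $A$-algebra map which sends $x,y,x',y'$ to $u/v,\ 1/v,\ u'/v',\ 1/v'$.
\end{lemma}
\begin{proof}
By Lemma \ref{lem:borel}, $\Hm\wedge\M\to\M\wedge\M$ is a Borel equivalence. So a right basis of $\Hm\wedge\Hm$ is a Borel basis. The finiteness condition holds because $a-b$ equals $2^i$ on $\tau_i$ and $2^i-1$ on $\xi_i$. Next,
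\[
\Phi(\M\wedge\M)=\Phi\M\wedge_\Hm(\Hm\wedge\Hm)\wedge_\Hm\Phi\M .
\]
By Proposition \ref{prop:phi} this is free over the right factor, on the products of the $x^\epsilon y^j$ with a right basis of $A$. The function $2a-3b$ is nonnegative on these. The formulas for $P$ and $\overline{P}$ follow. The last assertion holds because the Tate square is natural for $\iota\wedge\iota$ and for the two units.
\end{proof}

We cut each series in \eqref{eq:coaction} into a head, which lies in $P$, and a tail, which lies in $\wA$. For $i\geq0$ put
\begin{align*}
\tilde\xi_i&=\sum_{0\leq j\leq i}\xi_jy^{2^i-2^j},& f_i&=\sum_{j>i}\xi_jv^{2^j-2^{i+1}},\\
\tilde\tau_i&=\sum_{0\leq j\leq i}\tau_jy^{2^i-2^j},& g_i&=\sum_{j>i}\tau_jv^{2^j-2^{i+1}}.
\end{align*}
Polynomials of the form $\tilde\tau_i$ appear as a guess in \cite[Question 2]{SW}. With $n=2^i$, define elements of $P$ by
\begin{align*}
z_i&=y^{n}+y'\tilde\xi_i,& t_i&=\tilde\tau_i+xy^{n-1}+x'\tilde\xi_i,\\
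\zeta_i&=\tilde\xi_{i+1}+y'\tilde\xi_i^{\,2},& \omega_i&=z_it_i+x'\zeta_i .
\end{align*}
Their degrees are $|z_i|=(2n,n)$, $|t_i|=(2n-1,n-1)$, $|\zeta_i|=(4n-2,2n-1)$ and $|\omega_i|=(4n-1,2n-1)$.

\begin{lemma}\label{lem:identities}
In $\wA[v^{-1}]$ we have
\begin{align*}
z_i&=(v')^{n-1}\lambda^nf_i,& t_i&=(v')^{n-1}\lambda^n(u'f_i+v'g_i),\\
\zeta_i&=(v')^{2n-1}\lambda^{2n}(f_i^2+v'f_{i+1}),& \omega_i&=(v')^{2n-1}\lambda^{2n}(f_ig_i+u'f_{i+1}).
\end{align*}
\end{lemma}
\begin{proof}
Multiplying \eqref{eq:coaction} by $y^n$ gives
\[
y^nv'=\tilde\xi_i+v^nf_i,\qquad y^nu'=xy^{n-1}+\tilde\tau_i+v^ng_i .
\]
Multiply the first equation by $y'$ to get $z_i=y'v^nf_i$. Multiply it by $x'$ and add the second to get $t_i=v^n(x'f_i+g_i)$. Since $v=\lambda v'$, these are the first two formulas.

The definitions give $y'\zeta_i=z_i^2+z_{i+1}$, and the third formula follows from the first. Finally,
\[
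\omega_i=(v')^{2n-2}\lambda^{2n}\bigl(f_i(u'f_i+v'g_i)+u'(f_i^2+v'f_{i+1})\bigr),
\]
and the two terms $u'f_i^2$ cancel.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:A}]
The module $\TT^m\wedge\M$ has a Borel generator $e$ of degree $(4m,2m)$, and $v^me$ is its $\Phi$-generator. By Proposition \ref{prop:K}, the module $\TT^m\wedge K\wedge\M$ has a Borel basis $e_1,e_2$ for which $v^me_1$ and $v^m(ue_1+ve_2)$ form a $\Phi$-basis. The identities of Lemma \ref{lem:identities} are thus exactly the conditions of Lemma \ref{lem:glue}(1). For each $i\geq 0$, with $n=2^i$, we obtain three module maps to $\M\wedge\M$:
\[
\begin{array}{l|l|l}
\text{source}&\text{image of the Borel basis}&\text{image of the $\Phi$-basis}\\\hline
\TT^{n-1}\wedge K\wedge\M&\lambda^nf_i,\ \ \lambda^ng_i&z_i,\ \ t_i\\
\Sigma\TT^{2n-1}\wedge\M&\lambda^{2n}(f_ig_i+u'f_{i+1})&\omega_i\\
\TT^{2n-1}\wedge\M&\lambda^{2n}(f_i^2+v'f_{i+1})&\zeta_i
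\end{array}
\]
We also have $\tau_0\colon S^1\wedge\M\to\M\wedge\M$. Multiplying these maps, and using all powers of the maps in the last row, gives
\[
\psi\colon\mathbf{X}\wedge\M=\bigvee_\alpha X_\alpha\wedge\M\longrightarrow\M\wedge\M .
\]
We check that $\psi$ takes the product bases of the source to bases of the target.

In $\overline{A}$, the Borel images in the three rows reduce to $\xi_{i+1},\tau_{i+1}$, to $\xi_{i+1}\tau_{i+1}$, and to $\xi_{i+1}^2$. The product basis therefore reduces to the elements
\[
\tau_0^{\epsilon}\prod_{i\geq0}\xi_{i+1}^{a_i}\tau_{i+1}^{b_i}\xi_{i+1}^{2j_i},\qquad\epsilon,a_i,b_i\in\{0,1\},\quad j_i\geq0 .
\]
Each monomial of $\overline{A}$ occurs exactly once. By Lemma \ref{lem:bases}(1), $\psi$ is a Borel equivalence.

In $\overline{P}$ we have $x'=y'=0$. Hence
\[
z_i=y^{2^i},\qquad t_i=\tilde\tau_i+xy^{2^i-1},\qquad\omega_i=z_it_i,\qquad\zeta_i=\tilde\xi_{i+1}.
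\]
The product $\Phi$-basis reduces to the elements $\tau_0^\epsilon\prod_iz_i^{a_i}t_i^{b_i}\zeta_i^{j_i}$, with the same ranges of exponents. The products $\prod z_i^{a_i}$ run once through the powers of $y$. The substitution
\[
\tau_0\mapsto\tau_0,\qquad x\mapsto t_0=\tau_0+x,\qquad\tau_i\mapsto t_i\ \ (i\geq1),\qquad\xi_{i+1}\mapsto\zeta_i\ \ (i\geq 0)
\]
respects the relations of $\overline{P}$ and is unitriangular over $\F_2[y]$. It is thus an automorphism, and it takes the monomial basis to the elements above. By Lemma \ref{lem:bases}(2), $\psi^\Phi$ is an equivalence. Therefore $\psi$ is an equivalence.
\end{proof}

\begin{remark}
Over $\mathbb{C}$, Betti realization takes $\M$ to $\mathrm{H}\underline{\Z/2}$ \cite[Appendix A]{HVO}. It takes $K$ to the cofiber of the degree two map $S^{2\sigma}\to S^2$, which splits as $S^{1+\sigma}\vee S^{2+\sigma}$ after smashing with $\mathrm{H}\underline{\Z/2}$ \cite[Introduction]{SW}. So Theorem \ref{thm:A} realizes to the free decomposition of Hu and Kriz.
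\end{remark}

\section{Indecomposable summands and tilting modules}\label{s:tilt}

The two bases in Proposition \ref{prop:K} differ by the matrix
\[
\gamma=\begin{pmatrix}1&u\\0&v\end{pmatrix}=\begin{pmatrix}1&0\\0&v\end{pmatrix}E(u),\qquad\text{where }E(t)=\begin{pmatrix}1&t\\0&1\end{pmatrix}.
\]
It is a point of $\GL_2(B[v^{-1}])$, so it acts in every representation.

Let $Q$ be a finite dimensional representation of the algebraic group $\GL_2$ over $\F_2$ which is homogeneous of degree $n\in\Z$. We grade $Q$ by placing the subspace on which $\mathrm{diag}(t_1,t_2)$ acts by $t_1^{n-j}t_2^j$ in degree $(2n+j,n)$.

\begin{definition}
An $\M$-module $X$ \emph{realizes} $Q$ if it comes with a graded linear map $Q\to\pis X^h$ such that a homogeneous basis $(e_j)$ of $Q$ gives a Borel basis, and the elements $\gamma e_j\in\pis X^t$ are the images of a $\Phi$-basis.
\end{definition}

In that case $\pis X^h=B\otimes Q$ and $\pis X^\Phi=\gamma(C\otimes Q)\subseteq B[v^{-1}]\otimes Q$. The module $K\wedge\M$ realizes the standard representation $L$, and $\Sigma\TT\wedge\M$ realizes $\det$. Smash products over $\M$ realize tensor products. If $X$ is dualizable, then the dual bases show that its dual realizes $Q^*$.

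\begin{proposition}\label{prop:hom}
Suppose that $X$ and $X'$ realize representations $Q$ and $Q'$ of the same degree. Taking the Borel component defines a surjection
\[
[X,X']_\M\longrightarrow\Hom_{\GL_2}(Q,Q')
\]
which is compatible with composition. The composite of two maps in the kernels of such surjections is zero. A map whose image is an isomorphism is an equivalence.
\end{proposition}
\begin{proof}
All elements of $Q$ and $Q'$ have the same weight, and $B$ is $\F_2$ in weight zero. So the $B$-linear maps $B\otimes Q\to B\otimes Q'$ of degree zero are the graded linear maps $\varphi\colon Q\to Q'$. These are the maps which commute with the diagonal torus.

By Lemma \ref{lem:glue}(1), $\varphi$ comes from a module map if and only if $\gamma^{-1}\varphi\gamma$ has entries in $C$. Since $\varphi$ commutes with the torus,
\[
\gamma^{-1}\varphi\gamma=E(u)^{-1}\varphi E(u)=\varphi+\sum_{d\geq1}\varphi_du^d,
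\]
where the $\varphi_d$ are matrices over $\F_2$. The entries lie in $B$, and $B\cap C=\HH$. Modulo $k_{>0}$, the element $u^d$ equals $\tau^jv^j$ for $d=2j$ and $\tau^juv^j$ for $d=2j+1$. Hence the entries lie in $C$ if and only if all $\varphi_d$ vanish.

This says that $\varphi$ commutes with the upper triangular subgroup scheme. In that case $g\mapsto g\varphi g^{-1}$ descends to a morphism from $\mathbb{P}^1$ to an affine space, which is constant. So the condition is that $\varphi$ is $\GL_2$-equivariant.

The $\Phi$-component of a module map is the restriction of $\varphi$ to $\gamma(C\otimes Q)$. If $\varphi=0$, both components vanish and Lemma \ref{lem:glue}(2) applies. If $\varphi$ is invertible, then so are both components.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:B}]
Regard $Q_m$ as the tilting module of $\GL_2$ with highest weight $(m,0)$. The following facts are in \cite{Don} and \cite[Chapter II.E]{Jan}. The module $Q_m$ has a local endomorphism ring and contains the Weyl module of dimension $m+1$. The module $L^{\otimes n}$ is tilting, so
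\[
L^{\otimes n}\cong\bigoplus_j(\det\nolimits^j\otimes Q_{n-2j})^{\oplus d(n,j)},\qquad d(n,0)=1 .
\]

By Proposition \ref{prop:hom}, the endomorphism ring of $K^{\wedge m}\wedge\M$ is a square-zero extension of that of $L^{\otimes m}$. A projector onto $Q_m$ therefore lifts to an idempotent. Let $K_m$ be the corresponding summand. Choosing the basis of $L^{\otimes m}$ compatibly with the projector, we see that $K_m$ realizes $Q_m$. In particular $K_m^e$ is free of rank $\dim Q_m$, and the endomorphism ring of $K_m$ is local by Proposition \ref{prop:hom}.

The two sides of the asserted decomposition both realize $L^{\otimes n}$. They are equivalent by Proposition \ref{prop:hom}. Every power $K^{\wedge m}$ occurs among the $X_\alpha$ up to suspension, so every $K_m$ occurs in $\M\wedge\M$.

The module $K_1=K\wedge\M$ is compact and is a summand of $\M\wedge\M$. If $\M\wedge\M$ were a wedge of modules $S\wedge\M$ with $S$ a sphere, then the identity of $K_1$ would factor through a finite wedge of them. The same conclusion holds if the dual Steenrod algebra is flat. Indeed, in that case $\pi_{\star,\star}K_1$ is flat, so the K\"unneth map
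\[
\pi_{\star,\star}(DK\wedge\M)\otimes_{\pi_{\star,\star}\M}\pi_{\star,\star}K_1\to\pi_{\star,\star}(DK\wedge K_1)
\]
is an isomorphism for the dual two-cell complex $DK$, and the identity lies in its image. Since the endomorphism ring of $K_1$ is local, $K_1$ would be a retract of a single $S\wedge\M$. This is impossible, because $K_1^e$ has rank two.
\end{proof}

\section{The homotopy groups in all degrees}\label{s:groups}

To handle the spheres $S^{p\sigma}$ we separate isotropy once more, now with the simplicial space $\Es$. The cofiber of $\Es_+\to S^0$ is $\colim S^{n\sigma}$. Put $X^s=F(\Es_+,X)$. Since $\Es\times\EG\simeq\Es$, we have $(X^h)^s=X^s$, and there is a cartesian square
\begin{equation}\label{eq:square}
\vcenter{\xymatrix{X^h\ar[r]\ar[d]&X^h[a_\sigma^{-1}]\ar[d]\\X^s\ar[r]&X^s[a_\sigma^{-1}].}}
\end{equation}
By Lemma \ref{lem:borel}, $\pis\M^s=H^{*,*}(\Bs)=\HH[s]$, with $s\in H^{1,0}$. The mod $2$ Thom class of the real sign line bundle is an invertible class $o\in\pi_{1,0}(S^\sigma\wedge\M^s)$, and $a_\sigma=so$. Hence $\pis\M^s[a_\sigma^{-1}]=\HH[s^{\pm1}]$. Put $r=s^{-1}$.

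\begin{lemma}\label{lem:rings}
The rings above embed compatibly in $k_*[r^{\pm1},v^{\pm1}]$, with $u=rv+\rho$ and $\tau=r^2v+\rho r$. Their images are
\begin{align*}
\pis\M^s&=J,&\pis\M^s[a_\sigma^{-1}]&=k_*[r^{\pm1},v],\\
\pis\M^h[a_\sigma^{-1}]&=k_*[r,v],&\pis\M^t&=k_*[r,v^{\pm1}],
\end{align*}
and $C=k_*[r,v^{-1},r^2v]$.
\end{lemma}
\begin{proof}
The map $B\to\HH[s]$ sends $u$ to the class $\tau s$ of the double cover. The relation $\tau v=u^2+\rho u$ then shows that it sends $v$ to $\tau s^2+\rho s$. The images of $v^j$ and $uv^j$ have degrees $2j$ and $2j+1$ in $s$, with powers of $\tau$ as leading coefficients. So the map is injective. It gives the stated formulas for $u$ and $\tau$, and
\[
\HH[s]=J,\qquad\HH[s^{\pm1}]=k_*[r^{\pm1},\tau]=k_*[r^{\pm1},v].
\]

Put $D=\pis\M^h[a_\sigma^{-1}]$. By the injectivity just shown, \eqref{eq:square} gives a short exact sequence
\[
0\to B\to D\oplus\HH[s]\to\HH[s^{\pm1}]\to0 .
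\]
Thus $D$ is a subring of $\HH[s^{\pm1}]$ with $D\cap\HH[s]=B$. It contains $r$, because $\HH[s]$ vanishes in degree $(1,0)$. It follows that $D=B+\HH[r]=k_*[r,v]$.

The class $a_\sigma$ is invertible on $\M^t$, so there is a $B$-algebra map $D\to B[v^{-1}]$. Since $r=(u+\rho)/v$, it identifies $B[v^{-1}]$ with $D[v^{-1}]$. Finally, $C$ is generated over $k_*$ by $y=v^{-1}$, $x=r+\rho v^{-1}$ and $\tau=r^2v+\rho r$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:C}]
We prove the statement for any module $X$ which realizes a representation $Q$. By the Tate square and \eqref{eq:square}, $X$ is the limit of
\begin{equation}\label{eq:zigzag}
X^\Phi\longrightarrow X^t\longleftarrow X^h[a_\sigma^{-1}]\longrightarrow X^s[a_\sigma^{-1}]\longleftarrow X^s .
\end{equation}
We have $X^h\simeq\M^h\otimes Q$. So the homotopy of each of the last four terms is obtained by tensoring the corresponding ring of Lemma \ref{lem:rings} with $Q$.

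Smash the diagram with $S^{p\sigma}\wedge T^{q\sigma}$. On the three middle terms, undo this by the unit $a_\sigma^pW^q$, which shifts degrees by $(2q,q)$. The two outer maps are injective on homotopy. Since $V^q=v^qW^q$, the image of the first is $v^q\gamma(C\otimes Q)$. Since $o^p=r^pa_\sigma^p$, the image of the last is $r^pJ\otimes Q$.

The limit of \eqref{eq:zigzag} is the fiber of the map from the middle term to the sum of the cofibers of the two outer maps. On homotopy groups this map is $\delta$.
\end{proof}

\begin{corollary}\label{cor:groups}
Write $X_\alpha=\Sigma^{c_\alpha}\TT^{m_\alpha}\wedge K^{\wedge n_\alpha}$. For every sphere $S=S^{a+p\sigma,b+q\sigma}$ there are isomorphisms
\begin{align*}
[S,\M\wedge\M]&\cong\bigoplus_\alpha\,[S,\Sigma^{c_\alpha}\TT^{m_\alpha}\wedge K^{\wedge n_\alpha}\wedge\M],\\
[\M,S\wedge\M]&\cong\prod_\alpha\,[\Sigma^{c_\alpha+n_\alpha}\TT^{m_\alpha+n_\alpha},S\wedge K^{\wedge n_\alpha}\wedge\M].
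\end{align*}
Each group on the right is computed by Theorem \ref{thm:C}.
\end{corollary}
\begin{proof}
We have $[\M,S\wedge\M]=[\M\wedge\M,S\wedge\M]_\M$, so we can apply Theorem \ref{thm:A} to both groups. Since $L^*\cong\det^{-1}\otimes L$, Proposition \ref{prop:hom} gives $DK\wedge\M\simeq(\Sigma\TT)^{-1}\wedge K\wedge\M$.
\end{proof}

\begin{remark}
For $X=\M$, the diagram \eqref{eq:zigzag} presents $\M$ as a pullback of ring spectra over $\M^t\times\M^s[a_\sigma^{-1}]$. Hence $H^{\star,\star}_{C_2}(k,\underline{\Z/2})$ maps as a ring onto
\[
\bigoplus_{p,q}\bigl(k_*[r,v]\cap v^qC\cap r^pJ\bigr)\,a_\sigma^pW^q .
\]
The kernel consists of the groups $\coker\delta$. It has square zero, because the boundary map of the pullback is linear over the homotopy ring of $\M$.
\end{remark}

\section{Products and operations}\label{s:ops}

For an $\M$-module $X$, put $\Gamma(X)=\bigoplus_{q\in\Z}\pis(T^{q\sigma}\wedge X)$.

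\begin{theorem}\label{thm:ring}
The map $P\to\wA[v^{-1}]$ is injective. Taking geometric fixed points gives a surjective ring homomorphism
\[
\Gamma(\M\wedge\M)\longrightarrow\bigoplus_{q\in\Z}(P\cap v^{-q}\wA)\,V^q .
\]
Its kernel has square zero and is isomorphic to $\bigoplus_q\Sigma^{-1}\wA[v^{-1}]/(P+v^{-q}\wA)$.
\end{theorem}
\begin{proof}
By Theorem \ref{thm:A} and Lemma \ref{lem:bases}(1),
\[
P=\bigoplus_\alpha\pis(X_\alpha\wedge\M)^\Phi,\qquad\wA=\prod_\alpha\pis(X_\alpha\wedge\M)^h .
\]
For each $\alpha$, the two lattices embed in $\pis(X_\alpha\wedge\M)^t$. Hence $P$ and $\wA$ embed in $\wA[v^{-1}]$. The image and the kernel are now read off from the Mayer--Vietoris sequence of the Tate square, using $\wA W^q=v^{-q}\wA V^q$. Elements of the kernel have trivial Borel and $\Phi$-components, so their products vanish by Lemma \ref{lem:glue}(2).
\end{proof}

There is a dual description of operations. By Lemma \ref{lem:borel}, the graded group $[\M,\M^h]_{*,*}$ of Borel operations is $H^{*,*}(\BG_+\wedge\Hm)$. Its elements are the series $\sum b_I\mathrm{Sq}^I$ in Voevodsky's admissible monomials, with $b_I\in B$. Such a series $\varphi$ corresponds to a right module map $\M\wedge\M\to\M^h$ of some degree, and so defines a functional $\varphi\colon\wA[v^{-1}]\to B[v^{-1}]$.

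\begin{theorem}\label{thm:ops}
A Borel operation $W^q\varphi$ is induced by an operation $\M\to S^{a,b}\wedge T^{q\sigma}\wedge\M$ if and only if $\varphi(P)\subseteq v^qC$. Among the operations of these degrees, those which induce the zero Borel operation form an ideal of square zero under composition.
\end{theorem}
\begin{proof}
Apply Lemma \ref{lem:glue}(1) to each summand $X_\alpha\wedge\M$, with target $S^{a,b}\wedge T^{q\sigma}\wedge\M$. This gives the first assertion. The $\Phi$-component of an operation is determined by the restriction of $\varphi$ to $P$, so it vanishes when $\varphi$ does. The second assertion follows from Lemma \ref{lem:glue}(2).
\end{proof}

Modulo this ideal, composition is therefore the composition of Borel operations, which is given by Voevodsky's Adem and Cartan formulas \cite{V:rpo}.

It remains to describe the coproduct. For $q\geq0$ we have $B+v^qC=B[v^{-1}]$, so the part of $\Gamma(\M)$ with $q\geq0$ is
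\[
R=\bigoplus_{q\geq0}(B\cap v^qC)W^q .
\]
This $\HH$-algebra is generated by $V$, $W$ and $uW$, with the single relation
\[
(uW)^2=\tau VW+\rho(uW)W .
\]
Thus $\cC=\proj R$ is a conic over $\HH$. It is covered by $\{V\neq0\}=\spec C$ and $\{W\neq0\}=\spec B$. For an $\M$-module $X$, let $\cS(X)$ be the quasi-coherent sheaf on $\cC$ associated to $\Gamma(X)$. We suppress the internal bigrading.

\begin{corollary}\label{cor:sheaf}
The sheaf $\mathcal{E}=\cS(K\wedge\M)$ is an extension of $\mathcal{O}(1)$ by $\mathcal{O}$, and
\[
\cS(\M\wedge\M)\cong\bigoplus_\alpha\mathcal{E}^{\otimes n_\alpha}(m_\alpha)
\]
is locally free. Its relative spectrum is a flat affine groupoid over $\cC$. The structure maps of this groupoid are the unique extensions of those of the Hopf algebroid $(C,\,C\otimes_\HH A\otimes_\HH C)$, which is obtained from Voevodsky's $(\HH,A)$ by base change.
\end{corollary}
\begin{proof}
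The functor $\cS$ is homological and preserves sums, and $\cS(T^{q\sigma}\wedge\M)=\mathcal{O}(q)$. The classes $V\theta$ and $W\theta$ vanish, by Lemma \ref{lem:theta} and the injectivity of $\HH\to B$. So $\theta$ acts by zero on every $\cS(X)$. This gives the description of $\mathcal{E}$, and by the five lemma it gives $\mathcal{E}\otimes\cS(X)\cong\cS(K\wedge X)$. Theorem \ref{thm:A} now yields the decomposition, together with a K\"unneth isomorphism
\[
\cS(\M\wedge\M)\otimes\cS(X)\cong\cS(\M\wedge X).
\]

By Lemma \ref{lem:identities}, $z_0=y+y'$ lies in $P\cap\wA$, so it lifts to $\pi_{2,1}(\M\wedge\M)$. We have $W=yV$ and $W'=y'V$ on geometric fixed points. By Theorem \ref{thm:ring}, $W+W'$ is therefore a multiple of $V$ modulo nilpotents. Consequently the open subscheme
\[
\cC_j=\{V\neq0\}\cup\{W\neq0\}\subseteq\proj\Gamma(\M^{\wedge(j+1)})_{\geq0}
\]
does not depend on the smash factor from which $W$ is taken. For each factor, it is the relative spectrum of $\cS(\M^{\wedge(j+1)})$.

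The $\cC_j$ thus form a simplicial scheme. The K\"unneth isomorphism identifies $\cC_j$ with the $j$-fold fiber product of $\cC_1$ over $\cC$, and the twist provides inverses. Over $\{V\neq0\}$ we obtain the Hopf algebroid of $\Phi\M$, which is $(C,P)$. This open set is schematically dense in each $\cC_j$ by flatness. As the $\cC_j$ are separated, the structure maps are determined by their restrictions to it.
\end{proof}

\end{document}
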